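\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\nc}{\newcommand}
\nc{\ag}{\mathfrak{a}} \nc{\bg}{\mathfrak{b}} \nc{\cg}{\mathfrak{c}}
\nc{\fg}{\mathfrak{f}} \nc{\ggo}{\mathfrak{g}} \nc{\hg}{\mathfrak{h}}
\nc{\jg}{\mathfrak{j}} \nc{\kg}{\mathfrak{k}} \nc{\lgo}{\mathfrak{l}}
\nc{\mg}{\mathfrak{m}} \nc{\ngo}{\mathfrak{n}} \nc{\pg}{\mathfrak{p}}
\nc{\qg}{\mathfrak{q}} \nc{\rg}{\mathfrak{r}} \nc{\sg}{\mathfrak{s}}
\nc{\tg}{\mathfrak{t}} \nc{\ug}{\mathfrak{u}} \nc{\zg}{\mathfrak{z}}
\nc{\RR}{\mathbb{R}} \nc{\EE}{\mathbb{E}}
\nc{\la}{\langle} \nc{\ra}{\rangle} \nc{\ip}{\langle\cdot,\cdot\rangle}
\nc{\lb}{[\cdot,\cdot]} \nc{\unm}{\tfrac12} \nc{\unc}{\tfrac14}
\nc{\Ric}{\operatorname{Ric}} \nc{\Rm}{\operatorname{Rm}}
\nc{\Hess}{\operatorname{Hess}} \nc{\dv}{\operatorname{div}}
\nc{\ad}{\operatorname{ad}} \nc{\Ad}{\operatorname{Ad}}
\nc{\Der}{\operatorname{Der}} \nc{\tr}{\operatorname{tr}}
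\nc{\rad}{\operatorname{rad}} \nc{\nil}{\operatorname{nil}}
\nc{\Gl}{\mathrm{GL}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Homogeneous approximate Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a quantitative form of the structure theorem for Ricci soliton solvmanifolds, valid for all homogeneous manifolds. If a homogeneous Riemannian $n$-manifold satisfies the expanding Ricci soliton equation, for some vector field, up to an error $\delta\leq\varepsilon_n$, then it is a simply connected solvmanifold whose Lie bracket is within $C_n\sqrt{\delta}$ of that of a solsoliton. The exponent $1/2$ is optimal for every $n\geq3$, and $\varepsilon_n$ cannot be chosen independent of $n$.
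\end{abstract}

\maketitle

\section{Introduction}\label{intro}

It follows from the solution of the Alekseevskii conjecture by B\"ohm and Lafuente \cite{BL2} that every homogeneous expanding Ricci soliton is isometric to a {\it solsoliton}. This is a {\it solvmanifold} (a simply connected solvable Lie group with a left-invariant metric) whose Ricci operator is $\Ric=cI+D$, for a constant $c$ and a derivation $D$ of its Lie algebra $\sg$. We are interested in how much of this rigidity survives when the soliton equation holds only up to a small error.

The structure of solsolitons was determined by Lauret \cite[Theorem 4.8]{L2}. Normalize $c=-1$, let $\sg=\ag\oplus\ngo$ be the orthogonal decomposition with $\ngo$ the nilradical, and write $S(E)=\unm(E+E^t)$. Then $\Ric+I$ is a derivation if and only if
\begin{itemize}
\item[(i)] $\ngo$ is a nilsoliton, with Ricci operator in $-I+\Der(\ngo)$;
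\item[(ii)] $[\ag,\ag]=0$;
\item[(iii)] $\ad A$ is a normal operator for all $A\in\ag$;
\item[(iv)] $\la A,A\ra=\tr S(\ad A)^2$ for all $A\in\ag$.
\end{itemize}
Jablonski \cite{J1,J2} later showed that the vector field of a homogeneous soliton can be assumed to come from a derivation. Lafuente and Lauret \cite{LL} extended the structure theorem to non-solvable groups (see also \cite{JP}), and these results lead to the one in \cite{BL2}. For Einstein metrics, the theory now also covers cocompact actions of connected groups \cite{BL2,BL3,MW}. All these theorems concern exact solutions.

Our purpose is to allow an error term, with no hypothesis on the isometry group or on the vector field. Suppose that a connected homogeneous manifold $(M^n,g)$ satisfies
\begin{equation}\label{almost}
\left|\Ric+g+\unm\mathcal{L}_Xg\right|\leq\delta\qquad\mbox{for some vector field } X.
\end{equation}
We show that if $\delta\leq\varepsilon_n$, then $M$ is a solvmanifold, $X$ can be replaced by a derivation with no loss in $\delta$, and the same inner product space $\sg=\ag\oplus\ngo$ carries a Lie bracket $\lb'$ satisfying (i)--(iv) with
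$$
\left|\lb-\lb'\right|\leq C_n\sqrt{\delta}
$$
(see Theorem \ref{main}). For $\delta=0$ one recovers both Lauret's theorem and the Alekseevskii conjecture for solitons; the latter is not used in the proof. The exponent $1/2$ cannot be improved, and $\varepsilon_n$ must tend to zero with $n$ (see Section \ref{exa}). Our value of $\varepsilon_n$ comes from a compactness argument and is not explicit.

The main difficulty is that (\ref{almost}) gives no a priori bound on $X$ or on the structure constants. We first average $X$ over a cocompact amenable group $Q$ (see Section \ref{has}). We then write the mean square of the error as a sum of three nonnegative terms (see Section \ref{orb}), and deduce that $Q$ is transitive. The bracket $\lb'$ is produced by a moment map flow (see Section \ref{nil}).

Several ideas are borrowed. The use of a cocompact subgroup, of the weighted volume of nilpotent orbits and of a modified Helmholtz decomposition comes from \cite{BL2}. The integral identity is modelled on the entropy formulas of \cite{P,FIN}. The two Bochner inequalities in the proof of Proposition \ref{trans} have counterparts for Einstein metrics in the work of Martinez Wagner \cite{MW}, and the algebra of transvections used there is that of \cite{ORT}. The gradient inequality (\ref{neeman}) goes back to Neeman \cite{N} (see \cite[Theorem 4.7]{F}).

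\section{Homogeneous approximate solitons}\label{has}

We identify symmetric $2$-tensors with operators, so that $\unm\mathcal{L}_Xg=S(\nabla X)$. Tensor norms are Hilbert--Schmidt norms, and $C$ denotes positive constants depending only on $n=\dim M$.

\begin{definition}
A Riemannian manifold is a {\it $\delta$-soliton} if it has a smooth vector field $X$ such that $\Omega_X:=\Ric+I+S(\nabla X)$ satisfies $|\Omega_X|\leq\delta$ everywhere.
\end{definition}

For example, let $D$ be a derivation of the Lie algebra of a solvmanifold. The field generating the automorphisms $e^{-tD}$ has $\Omega_X=\Ric+I-S(D)$, a left-invariant tensor.

Let $M$ be connected and homogeneous. Let $G$ be the identity component of its isometry group, $Z(G)$ its center, and $\ggo$ the Lie algebra of all Killing fields, with center $\zg(\ggo)$. Take a Levi decomposition $\ggo=\lgo\oplus\rg$ and a minimal parabolic subalgebra $\pg=\mg\oplus\bg\oplus\ug$ of $\lgo$. Here $\bg$ and $\ug$ are the abelian and nilpotent Iwasawa subalgebras, and $\mg$ contains the compact factors of $\lgo$. A vector in a finite-dimensional $\lgo$-module which is killed by $\pg$ is killed by $\lgo$. Put
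$$
\qg=\pg\oplus\rg,\qquad\ngo=\ug\oplus\nil(\ggo),\qquad Q=Z(G)Q^0,
$$
where $\nil(\ggo)$ is the nilradical and $Q^0$ is the connected subgroup corresponding to $\qg$. Then $\ngo$ is an ideal of $\qg$ whose elements are $\ad$-nilpotent on $\ggo$. The quotient $\qg/\ngo$ is of {\it compact type} (compact semisimple plus abelian), and the image of $\bg$ is central in it.

The group $Q$ is amenable. It has finite index in the normalizer $N_G(\qg)$, because the linear group $\Ad(\exp\lgo)$ has finite center. As $G/N_G(\qg)$ is a flag manifold, $Q$ is closed and $M/Q$ is compact. We fix a right Haar measure $dq$ and a nonnegative $\chi\in C_c^\infty(M)$ with $\int_Q\chi(qx)\,dq=1$ for all $x$.

A nonzero $U\in\ngo$ has no zeros. Indeed, if it had one, $\ad U$ would be semisimple and nilpotent, so $U$ would be central and would vanish everywhere by transitivity. Thus $\ngo$ spans a $Q$-invariant {\it vertical} subbundle of $TM$. Its orthogonal complement is called {\it horizontal}, and we write $\xi=\xi^v+\xi^h$ accordingly.

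\begin{lemma}\label{aver}
Let $M$ be a homogeneous $\delta$-soliton and $\delta'>\delta$. Then there is a smooth vector field $X$ with $|\Omega_X|\leq\delta'$ such that
$$
q_*X-X\in\ngo\quad\forall q\in Q,\qquad z_*X-X\in\zg(\ggo)\quad\forall z\in Z(G).
$$
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the set of classes modulo $\ggo$ of continuous vector fields with $|\Omega_X|\leq\delta$ in the sense of distributions. Every Killing field on a sufficiently large connected domain extends to $M$, since the dimension of the space of such fields stabilizes as the domain grows. On a smooth bounded domain of this kind, Korn's inequality bounds the $W^{1,p}$ norm of $X$ modulo $\ggo$ by the $L^p$ norm of $S(\nabla X)$. Taking $p>n$, we see that $\mathcal K$ is compact for locally uniform convergence. It is also nonempty, convex and $G$-invariant, so $Q$ has a fixed point in it. We get a continuous $X$ with $q_*X-X\in\ggo$ for all $q\in Q$.

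By mollifying the dual $1$-form in charts, we find smooth fields $X_j$ converging uniformly to $X$ on the support of $\chi$, with $|\Omega_{X_j}|\leq\delta+o(1)$ there. The field
$$
X+\int_Qq^*\big(\chi(X_j-X)\big)\,dq=\int_Q(\chi\circ q)\,(q^*X_j+X-q^*X)\,dq
$$
is smooth and differs from $X$ by a $Q$-invariant field. Its error tensor is
$$
\int_Qq^*\big(\chi\Omega_{X_j}+S(d\chi\otimes(X_j-X))\big)\,dq,
$$
which has norm at most $\delta'$ for large $j$. So we may assume $X$ is smooth.

Now $\kappa(V)=[X,V]$ is a cocycle $\qg\to\ggo$, and adding a Killing field to $X$ changes it by a coboundary. The class of $\kappa|_\rg$ in $H^1(\rg,\ggo)$ is killed by $\pg$, hence by $\lgo$. By complete reducibility we may assume that $\kappa|_\rg$ is $\lgo$-equivariant. Its extension by zero on $\lgo$ is then a derivation $D$ of $\ggo$, and $D\ggo=D\rg\subset\nil(\ggo)$.

The cocycle $\kappa-D$ vanishes on $\rg$, so it takes values in the centralizer of $\rg$. This is the direct sum of a semisimple ideal $\lgo'\subset\lgo$ and the center of $\rg$, and the latter lies in $\ngo$. Let $\kappa':\pg\to\lgo'$ be the corresponding component. As $\mg\oplus\bg$ acts semisimply on cochains and trivially on cohomology, we can add to $X$ an element of $\lgo'$ making $\kappa'$ equivariant for $\mg\oplus\bg$. Then $\kappa'(\ug)\subset\ug$, by looking at $\bg$-weights. For $V\in\mg\oplus\bg$ the cocycle identity gives $[\kappa'(V),\pg]=0$, so $\kappa'(V)=0$. Hence $\kappa(\qg)\subset\ngo$, which proves the claim for $q\in Q^0$.

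Finally, if $z\in Z(G)$, then $z_*X-X$ is fixed by $Q$, since $z$ commutes with $Q$ and acts trivially on $\ggo$. It therefore lies in $\zg(\ggo)\subset\ngo$.
\end{proof}

\section{Almost critical nilpotent Lie brackets}\label{nil}

We shall use the stratification of the variety of nilpotent Lie algebras in the following form (see \cite{L1}, \cite[Theorem 3.1]{L2} and \cite[Section 4]{BL1}). The numbers $\lambda_i$ are the eigenvalues of $I+\beta/|\beta|^2$, where $\beta$ labels the stratum; they all equal $1$ in the abelian case.

\begin{theorem}\label{strata}
Every nilpotent Lie algebra $\ngo$ has a decreasing filtration $(F_\lambda)_{\lambda\in\RR}$ with the following properties. Its jumps $\lambda_1,\dots,\lambda_{\dim\ngo}$, counted with multiplicity, are positive and lie in a finite set depending only on $\dim\ngo$. Moreover,
\begin{itemize}
\item[(a)] $[F_\lambda,F_{\lambda'}]\subset F_{\lambda+\lambda'}$;
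\item[(b)] every $D\in\Der(\ngo)$ preserves the filtration, and $\sum_\lambda\lambda\tr D|_{F_\lambda/F_{>\lambda}}=\tr D$;
\item[(c)] $\sum\lambda_i^2=\sum\lambda_i$.
\end{itemize}
\end{theorem}

Given an inner product on $\ngo$, let $\beta^+$ be the symmetric operator which equals $\lambda$ on the orthogonal complement of $F_{>\lambda}$ in $F_\lambda$.

Consider tuples $v=(\mu,A_1,\dots,A_k)$ formed by a skew-symmetric bracket and $k\leq n$ endomorphisms of the Euclidean space $\ngo$, where $\dim\ngo\leq n$. Put $|v|^2=\sum_{i,j}|\mu(e_i,e_j)|^2+2\sum|A_a|^2$. Let $\pi$ be the derivative of the natural $\Gl(\ngo)$-action, and define a symmetric operator $R(v)$ by $\tr R(v)E=\unc\la\pi(E)v,v\ra$. If $\mu$ is a nilpotent Lie bracket, with Ricci operator $\Ric_\mu$, then (see \cite[Section 4]{L2})
$$
R(v)=\Ric_\mu+\unm\sum[A_a,A_a^t],\qquad\tr\Ric_\mu=-\unc|\mu|^2,
$$
and
\begin{equation}\label{transp}
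\tr\Ric_\mu[A,A^t]=\unc|\pi(A^t)\mu|^2\qquad\forall A\in\Der(\mu).
\end{equation}

\begin{proposition}\label{flow}
Assume that $\mu$ is a nilpotent Lie bracket, that the $A_a$ are derivations of $\mu$ generating a Lie algebra of compact type, and that $\pi(\beta^+)v=0$. If $\epsilon:=|R(v)+I-\beta^+|$ is small enough in terms of $n$, then there is $v'=(\mu',A'_a)$ in the closure of $\Gl(\ngo)\cdot v$ such that
$$
|v-v'|\leq C\sqrt{\epsilon},\qquad\Ric_{\mu'}=-I+\beta^+,\qquad\beta^+\in\Der(\mu'),
$$
and each $A'_a$ is a normal operator with $A'_a,(A_a')^t\in\Der(\mu')$.
\end{proposition}

\begin{proof}
Put $\beta'=\beta^+-I$, so that $\tr\beta'=-|\beta'|^2$ by Theorem \ref{strata} (c). On the kernel of $\pi(\beta^+)$, the operator $R(v)$ commutes with $\beta^+$. Let $m=m(v)$ be its component orthogonal to $\beta'$. We claim that on this kernel
\begin{equation}\label{neeman}
|\pi(m)v|^2\geq|m|^3/C.
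\end{equation}
We may assume that $m$ and $\beta^+$ are diagonal and that $|m|=1$. Decompose $v=\sum v_\alpha$ into weight vectors for the diagonal matrices. If the claim fails, there is a sequence with $m\to m_\infty$ and $\sum\la\alpha,m\ra^2|v_\alpha|^2\to0$. Then $v_\alpha\to0$ whenever $\la\alpha,m_\infty\ra\ne0$. Hence $\la m,m_\infty\ra=\unc\sum\la\alpha,m_\infty\ra|v_\alpha|^2\to0$, which is absurd.

The flow $\dot v=-\pi(m)v$ preserves both the kernel and the orbit, and along it $\frac{d}{dt}|m|^2=-|\dot v|^2$. By (\ref{neeman}), $|\dot v|\leq-C\frac{d}{dt}|m|^{1/2}$. So the flow converges to some $v'$ with $m(v')=0$ and $|v-v'|\leq C\sqrt\epsilon$.

Write $R(v')=t\beta'$. If $\beta'\neq0$, taking traces gives $|\mu'|^2=4t|\beta'|^2$, whereas $|\mu|^2=4|\beta'|^2+O(\epsilon)$. Thus $t=1+O(\sqrt\epsilon)$. The operator $N=\unm\sum[A'_a,(A'_a)^t]$ is orthogonal to $\beta'$, because the $A_a'$ commute with $\beta'$. Pairing $\Ric_{\mu'}+N=t\beta'$ with $N$ and using (\ref{transp}), we get $N=0$ and $(A'_a)^t\in\Der(\mu')$. Rescaling $\mu'$ by $t^{-1/2}$ gives $\Ric_{\mu'}=\beta'$. No rescaling is needed if $\beta'=0$, as then $\mu'=0$.

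Since $N=0$, the tuple $(A'_a)$ minimizes $\sum|A'_a|^2$ in its conjugacy class (see \cite{RS}). It generates a quotient of the Lie algebra generated by the $A_a$, which is again of compact type. In an irreducible representation of such an algebra, every element acts as a real scalar plus a skew-symmetric operator, for a suitable inner product. Degenerating to the sum of the composition factors, we see that the minimum is at most the sum of the squared moduli of all eigenvalues of the $A_a'$. Equality must therefore hold in Schur's inequality for each $A'_a$, that is, $A'_a$ is normal.
\end{proof}

\section{Ricci curvature along nilpotent orbits}\label{orb}

Throughout this section, $M$ is homogeneous, $X$ has the two invariance properties in Lemma \ref{aver}, and $|\Omega_X|\leq\delta\leq\unm$. In particular $X$ normalizes $\ngo$, and $X^h$ and $\Omega_X$ are $Q$-invariant. For a horizontal vector $e$, the shape operator $L_e$ is the symmetric map of the vertical space given by $\la L_eU,U'\ra=\la\nabla_eU,U'\ra$, for $U,U'\in\ngo$.

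Let $F\subset\qg$ be a subalgebra, and let $v_F$ be the square root of the Gram determinant of a fixed basis of $F$. At a point where $v_F\neq0$, choose a basis $\{U_i\}$ of $F$ with orthonormal values, and write $\tr_F$ for the trace over their span. If a vector field $\xi$ normalizes $F$, then
\begin{equation}\label{first}
\xi(\log v_F)=\tr_FS(\nabla\xi)+\tr\ad\xi|_F.
\end{equation}
If $\{e_p\}$ is an orthonormal basis of the normal space, we also have
\begin{equation}\label{second}
\begin{split}
\Delta\log v_F=&-\tr_F\Ric+\sum\la\nabla_{e_p}U_i,e_q\ra^2\\
&-\unc\sum\la[U_i,U_j],U_k\ra^2-\unm\sum\tr(\ad U_i|_F)^2.
\end{split}
\end{equation}
To see this, insert $\unm\Delta|U|^2=|\nabla U|^2-\Ric(U,U)$ into $\Delta\log v_F=\unm\tr\Delta h-\unm|\nabla h|^2$, where $h=(\la U_i,U_j\ra)$. The terms with exactly one normal index cancel, and Koszul's formula turns those with no normal index into the second line.

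Let $(F_\lambda)$ be any $Q$-invariant filtration of $\ngo$ with positive jumps and $[F_\lambda,F_{\lambda'}]\subset F_{\lambda+\lambda'}$. It defines a $Q$-invariant symmetric operator $W$ on $TM$, in the same way as $\beta^+$ was defined, extended by zero on horizontal vectors. Put $\varphi_W=\int_0^\infty\log v_{F_\lambda}\,d\lambda$. Its gradient is horizontal and $Q$-invariant, with $\la\nabla\varphi_W,e\ra=\la L_e,W\ra$. Choose the $U_i\in\ngo$ to be eigenvectors of $W$ at the given point, with eigenvalues $\lambda_i$, and let $\{e_a\}$ be a horizontal orthonormal basis. Each $F_\lambda$ is a nilpotent ideal, so $2\la\nabla_{U_i}U_k,U_j\ra=\la[U_i,U_j],U_k\ra$ whenever $\lambda_i,\lambda_j<\lambda_k$. Thus (\ref{second}) gives $\Delta\varphi_W=\Theta(W)-\la\Ric,W\ra$ (compare \cite[Section 5]{BL2}), where
\begin{equation}\label{theta}
\begin{split}
\Theta(W):=&\sum\lambda_i\la\nabla_{e_a}U_i,e_b\ra^2+2\sum_{\lambda_i<\lambda_k}(\lambda_k-\lambda_i)\la L_{e_a}U_i,U_k\ra^2\\
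&+\unc\sum(\lambda_k-\lambda_i-\lambda_j)\la[U_i,U_j],U_k\ra^2.
\end{split}
\end{equation}
Every term in (\ref{theta}) is nonnegative. For the filtration of Theorem \ref{strata} we have $W=\beta^+$, and we write $\varphi=\varphi_{\beta^+}$. By part (b) of that theorem, $e^{-\varphi}\circ q=\det\Ad(q)|_\ngo\,e^{-\varphi}$ for $q\in Q$. Note that $\det\Ad(q)|_\ngo=\det\Ad(q)|_\qg$.

We next introduce a mean. For a function $w$ with $w+\varphi$ invariant under $Q$, put
$$
\dv_w\xi=\dv\xi+\xi(w),\qquad\Delta_w=\dv_w\nabla,\qquad\Ric_w=\Ric-\Hess w,
$$
and let $\EE[u]=\int_M\chi ue^w$ for $Q$-invariant functions $u$. We normalize $w$ so that $\EE[1]=1$. The measure $e^w\,d\mathrm{vol}$ transforms under $Q$ by the ratio of right and left Haar measures, so Fubini's theorem gives
\begin{equation}\label{fub}
\int_M\psi e^w=\EE\Big[\int_Q\psi\circ q\,dq\Big]\qquad\forall\psi\in C_c(M).
\end{equation}
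Taking $\psi=\xi(\chi)$, we find that $\EE[\dv_w\xi]=0$ for every $Q$-invariant vector field $\xi$.

We choose $w$ so that
\begin{equation}\label{helm}
\dv_w(\nabla w+X^h)=0.
\end{equation}
Indeed, $u\mapsto e^{\varphi}\dv\big(\nabla(e^{-\varphi}u)+e^{-\varphi}uX^h\big)$ is the Laplacian plus $Q$-invariant lower order terms. Since $M/Q$ is compact, the Krein--Rutman theorem gives a positive $Q$-invariant eigenfunction $u$. With $e^w=e^{-\varphi}u$, the left side of (\ref{helm}) is constant, and it has mean zero.

Elements of $\qg$ act on $w$ by constants, so $\la\nabla w,\nabla\log v_F\ra=\tr_F\Hess w$. Thus (\ref{second}) remains true with $\Delta_w$ and $\Ric_w$ in place of $\Delta$ and $\Ric$. In particular,
\begin{equation}\label{lapW}
\Delta_w\varphi_W=\Theta(W)-\la\Ric_w,W\ra,\qquad\EE[\Theta(W)]=\EE\la\Ric_w,W\ra.
\end{equation}

\begin{proposition}\label{pyth}
Let $P=\Ric_w+I-\beta^+$, $\xi=X+\nabla w$ and $T=S(\nabla\xi)$. Then
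$$
\EE|\Omega_X|^2=\EE|P|^2+\EE|\beta^++T|^2+2\,\EE[\Theta(\beta^+)].
$$
In particular, $\EE|P|^2+2\,\EE[\Theta(\beta^+)]\leq\delta^2$.
\end{proposition}

\begin{proof}
The scalar curvature is constant, so the Bianchi identity gives $\dv_w\Ric_w=-d\sigma$, where $\sigma=\Delta w+\unm|\nabla w|^2$. For any vector field $\zeta$, commuting derivatives then yields
$$
\dv_w\dv_wS(\nabla\zeta)=\Delta_w\dv_w\zeta+\la\Ric_w,S(\nabla\zeta)\ra-\zeta(\sigma).
$$
If $S(\nabla\zeta)$ and $\dv_w\zeta$ are $Q$-invariant, it follows that
\begin{equation}\label{bianchi}
\EE\la\Ric_w,S(\nabla\zeta)\ra=\EE[\zeta(\sigma)].
\end{equation}

Let $D=\ad X|_\ngo$. Since $X^h$ and $\nabla w$ commute with $\ngo$, both $\xi$ and $X^v$ act on $\ngo$ as $D$. The horizontal trace of $\nabla X^v$ vanishes, so $\dv X^v=-\tr D$ by (\ref{first}). Together with (\ref{helm}), this gives $\dv_w\xi=-\tr D$, that is, $\tr T=-\xi(w)-\tr D$. On the other hand, (\ref{first}) and Theorem \ref{strata} (b) give $\la\beta^+,T\ra=\xi(\varphi)-\tr D$. Hence
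$$
\la\beta^+-I,T\ra=\xi(\varphi+w).
$$
For a $Q$-invariant function $u$ we have $\xi(u)=\dv_w(u\xi^h)$ by (\ref{helm}), so $\EE[\xi(u)]=0$. Applying this to $\varphi+w$ and to $\sigma$, and using (\ref{bianchi}), we obtain $\EE\la P,T\ra=0$. Also, $\EE\la P,\beta^+\ra=\EE[\Theta(\beta^+)]$ by (\ref{lapW}) and Theorem \ref{strata} (c). It remains to square $\Omega_X=P+(\beta^++T)$.
\end{proof}

\begin{lemma}\label{boch}
Let $Y\in\qg$. Wherever $Y^h\ne0$ we have, with $e=Y^h/|Y^h|$,
$$
\Delta_w\log|Y^h|\geq1-|L_e|^2-|P|-C\,\Theta(\beta^+).
$$
\end{lemma}

\begin{proof}
We may add to $Y$ an element of $\ngo$ so that it is horizontal at the given point; then $L_{Y^h}=S(\ad Y|_\ngo)$ there. We have $|Y^h|=v_{\ngo+\RR Y}/v_\ngo$, so we subtract the two weighted formulas (\ref{second}). The Ricci terms contribute $1-P(e,e)$, and the second lines contribute $-|L_e|^2$. The remaining sum is nonnegative for $\ngo+\RR Y$, and at most $C\,\Theta(\beta^+)$ for $\ngo$.
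\end{proof}

\begin{proposition}\label{bdd}
The manifolds $M$ and $M/Z(G)$ have curvature bounded by $C$ and injectivity radius at least $1/C$. Moreover, $\EE|\nabla w|^2\leq C$.
\end{proposition}

\begin{proof}
Write $\|\cdot\|^2=\EE|\cdot|^2$ and $u=\Delta_ww=2\sigma-\Delta w$, which has mean zero. We know that $\|\Ric_w\|\leq C$. By (\ref{bianchi}) with $\zeta=\nabla w$,
$$
\|u\|^2=-2\,\EE\la\Ric_w,\Hess w\ra+\EE[u\tr\Ric_w],
$$
so $\|u\|^2\leq C(1+\|\Hess w\|)$. Since $|\nabla w|^2=u-\Delta w$, Bochner's formula gives
$$
\|\Hess w\|^2=\|u\|^2-\EE[\Ric_w(\nabla w,\nabla w)]\leq C(1+\|\Hess w\|).
$$
Thus $\|\Hess w\|$, $\EE|\nabla w|^2=-\EE[\Delta w]$ and the constant $|\Ric|$ are bounded. By the gap theorem of \cite{BLS}, every homogeneous $n$-manifold satisfies $|\Rm|\leq C|\Ric|$. Each $U\in\zg(\ggo)$ has constant length, so $|\nabla U|^2=\Ric(U,U)$, and O'Neill's formula bounds the curvature of $M/Z(G)$.

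It remains to rule out short geodesic loops. A loop in either space gives a unit speed geodesic $\gamma:[0,d]\to M$ with $\gamma(d)=z\gamma(0)$, $z\in Z(G)$, where either $z=1$ or $\gamma'\perp\zg(\ggo)$. Every $V\in\ggo$ is $z$-invariant and has $\la V,\gamma'\ra$ constant, so $\gamma'(d)=z_*\gamma'(0)$. Integrating the Jacobi equation, we get
$$
0\leq\int_0^d|\nabla_{\gamma'}V|^2=\int_0^d\la\Rm(V,\gamma')\gamma',V\ra\leq C\int_0^d|V|^2.
$$
For small $d$, it follows that $V$ differs from a parallel field along $\gamma$ by at most $Cd|V_{\gamma(0)}|$. Summing over Killing fields whose values form an orthonormal basis at $\gamma(0)$, we obtain $\int_0^d\Ric(\gamma',\gamma')\geq-Cd^2$. On the other hand, $\int_0^d\la\nabla_{\gamma'}X,\gamma'\ra=\la z^*X-X,\gamma'(0)\ra=0$, and so
\begin{equation}\label{loop}
\int_0^d\Ric(\gamma',\gamma')\leq-(1-\delta)d.
\end{equation}
Therefore $d\geq1/C$.
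\end{proof}

Consequently, any sequence $(M_j,o_j)$ of such $n$-manifolds subconverges in the pointed $C^{1,\alpha}$ topology (see \cite[Chapter 11]{Pt}). The limit $(M_\infty,o)$ is homogeneous, hence real analytic \cite[Theorem 4.4]{Pd}. We measure Killing fields by the {\it jet norm} $\|V\|_x^2=|V_x|^2+|\nabla V|_x^2$. Since $|\nabla^2V|\leq C|V|$, Killing fields of bounded jet norm subconverge locally in $C^1$ to Killing fields of $M_\infty$. Thus, along a subsequence, $\ngo_j\subset\qg_j\subset\ggo_j$ converge to Lie algebras of Killing fields $\ngo_\infty\subset\qg_\infty\subset\ggo_\infty$ of the same dimensions. The algebra $\ggo_\infty$ need not be transitive.

\begin{lemma}\label{zeros}
A nonzero $V\in\ggo_\infty$ which is $\ad$-nilpotent on $\ggo_\infty$ has no zeros. Consequently, on every $M$ as above, $|\nabla U|\leq C|U|$ for all $U\in\ngo$.
\end{lemma}

\begin{proof}
By homogeneity, the singular values of the evaluation map $(\ggo_j,\|\cdot\|_x)\to T_xM_j$ do not depend on $x$. So the values of $\ggo_\infty$ form a subbundle $\mathcal D\subset TM_\infty$. If $V_x=0$, then $\ad V$ is skew-symmetric for $\|\cdot\|_x$, and hence zero. This says that $\nabla V|_x$ vanishes on $\mathcal D_x$. Its image lies in $\mathcal D_x$, because $V$ is a section of $\mathcal D$ vanishing at $x$. Being skew-symmetric, $\nabla V|_x$ is zero, and so $V=0$.

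If the second assertion failed, a sequence of counterexamples of jet norm one would converge to such a $V\ne0$ with a zero.
\end{proof}

\section{Structure of approximate solitons}\label{structure}

We can now state our main result.

\begin{theorem}\label{main}
For each $n$ there are $\varepsilon_n,C_n>0$ with the following property. Every connected homogeneous $\delta$-soliton of dimension $n$ with $\delta\leq\varepsilon_n$ is isometric to a solvmanifold $S$, and in particular is diffeomorphic to $\RR^n$. The metric Lie algebra $(\sg,\lb,\ip)$ of $S$, with nilradical $\ngo$ and $\ag=\ngo^\perp$, satisfies:
\begin{itemize}
\item[(a)] $|\Ric+I-S(D)|\leq\delta$ for some $D\in\Der(\sg)$.
\item[(b)] $|[A,B]|\leq C_n\delta$ and $|\tr S(\ad A|_\ngo)^2-1|\leq C_n\delta$ for all unit vectors $A,B\in\ag$.
\item[(c)] There is a solvable Lie bracket $\lb'$ on $\sg$, with nilradical $\ngo$, such that
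$$
|\lb-\lb'|\leq C_n\sqrt\delta
$$
and $(\sg,\lb',\ip)$ satisfies conditions {\rm (i)--(iv)} of Section \ref{intro}. It is therefore a solsoliton with $c=-1$.
\end{itemize}
\end{theorem}

The main step is the following.

\begin{proposition}\label{trans}
If $\delta$ is small enough in terms of $n$, then $Q^0$ acts transitively on $M$.
\end{proposition}

\begin{proof}
Suppose there is a sequence of counterexamples $M_j$ with $0<\delta_j\to0$, with vector fields given by Lemma \ref{aver}. We omit the index $j$ when possible. Since $\qg\ne\ggo$, we have $\bg\neq0$. Let $Y\in\bg$ be the element on which all simple restricted roots equal $1$. As $\dim\ggo\leq n(n+1)/2$, the eigenvalues of $\ad Y$ on $\ggo$ lie in a finite set depending only on $n$. Those on $\ggo/\qg$ have absolute value at least $1$, and $b:=\tr(\ad Y|_\ngo)^2\in[1,C]$.

\smallskip\noindent{\it Step 1: $Y^h$ is almost a gradient.}
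Let $(F_\lambda)$ be the filtration of Theorem \ref{strata}. Choose an $\ad Y$-invariant complement of $F_{>\lambda}$ in $F_\lambda$, and give its $\nu$-eigenspace the weight $\lambda+s\nu$. If $s=s(n)>0$ is small enough, distinct pairs $(\lambda,\nu)$ get distinct positive weights, and these define a refinement of $(F_\lambda)$ compatible with the bracket. The refinement is $Q$-invariant, because $[\ngo,F_\lambda]\subset F_{>\lambda}$ and $Y$ is central modulo $\ngo$. Its operator is $W=\beta^++sJ$, where $J$ has eigenvalues $\nu$ and $|J|^2=b$. By Theorem \ref{strata} (b), $\la I-\beta^+,J\ra=0$. Hence (\ref{lapW}) and Proposition \ref{pyth} give
$$
\EE[\Theta(W)]=\EE\la P,W\ra\leq C\delta.
$$

Put $f=(\varphi_W-\varphi)/s$. Then $\la\nabla f,e\ra=\la L_e,J\ra$ for horizontal $e$, and $\la\nabla f,Y^h\ra=b$ by (\ref{first}). The $Q$-invariant functions
$$
t=|\nabla f|^2/b,\qquad t_0=b/|Y^h|^2
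$$
therefore satisfy $0<t_0\leq t$. By Lemma \ref{zeros}, the functions $t$, $\Theta(W)$ and $\Theta(\beta^+)$ are bounded by $C$. Since $\Delta_wf=(\Theta(W)-\Theta(\beta^+))/s-\la P,J\ra$, we get $\EE(\Delta_wf)^2\leq C\delta$. The vertical block of $\Hess f$ is $L_{\nabla f}$, so $|\Hess f|^2\geq\la L_{\nabla f},J\ra^2/b=bt^2$. Bochner's formula now gives
$$
b\,\EE[t^2]\leq\EE(\Delta_wf)^2-\EE[\Ric_w(\nabla f,\nabla f)]\leq b\,\EE[t]+C\delta.
$$

For any $\tilde Y\in Y+\ngo$, the operator $\ad\tilde Y|_\ngo$ is block triangular with respect to the eigenspaces of $W$, and its diagonal part is $J$. So the diagonal part of $L_{Y^h}$ is $J$. By (\ref{theta}), $|L_e|^2\leq t_0+C\,\Theta(W)$ for $e=Y^h/|Y^h|$. Taking means in Lemma \ref{boch}, we obtain $\EE[t_0]\geq1-C\delta$. Combining these estimates,
$$
\EE[\eta]\leq C\delta,\qquad\mbox{where}\quad\eta:=(t-1)^2+(t-t_0)+\Theta(W)\geq0.
$$

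\smallskip\noindent{\it Step 2: passing to the limit.}
Fix $r>0$ smaller than half the bound on the injectivity radius. All $r$-balls have the same volume, so (\ref{fub}) shows that for any $Q$-invariant $u$,
$$
\int_M\chi(x)\Big(\int_{B(x,r)}(u-\EE[u])e^w\Big)dx=0.
$$
Apply this to $u=\eta/\sqrt\delta+|\nabla w|^2$. We get points $o_j$ such that, if $\rho_j$ is the multiple of $e^{w}$ with integral one on $B_j=B(o_j,r)$, then
$$
\int_{B_j}\eta_j\rho_j\to0,\qquad\int_{B_j}|\nabla\sqrt{\rho_j}|^2\leq C.
$$
Pass to a limit $(M_\infty,o)$, in such a way that the filtrations also converge. By Lemma \ref{zeros}, $\ngo_\infty$ has no zeros, so $\nabla f$ and $\Theta(W)$ converge locally uniformly. By Rellich's theorem, $\sqrt{\rho_j}$ subconverges in $L^2$ and almost everywhere to a nonzero function. Hence, along a subsequence, $\eta_j\to0$ pointwise on a set $\mathcal O\subset M_\infty$ of positive measure.

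Add to $Y_j$ an element of $\ngo_j$ to make it horizontal at $o_j$. This changes neither $Y_j^h$ nor the eigenvalues of $\ad Y_j$. The jet norms $\|Y_j\|_{o_j}$ are then bounded. Otherwise $Y_j/\|Y_j\|_{o_j}$ would subconverge to a nonzero $\ad$-nilpotent field whose horizontal part vanishes on $\mathcal O$, and so everywhere by analyticity. This field would vanish at $o$, contradicting Lemma \ref{zeros}.

So we may assume that $Y_j\to Y\in\qg_\infty$, where $\ad Y$ is invertible on $\ggo_\infty/\qg_\infty$. Since $|Y^h-\nabla f|^2=b(t_0^{-1}-2+t)$, the identities
$$
\Theta(W)=0,\qquad Y^h=\nabla f
$$
hold on $\mathcal O$, and hence on all of $M_\infty$.

\smallskip\noindent{\it Step 3: $Y$ is a transvection.}
As the first sum in (\ref{theta}) vanishes, the horizontal distribution of $M_\infty$ is integrable with totally geodesic leaves. Along a leaf, $Y^h$ is both a Killing field and a gradient, so it is parallel. Thus, for horizontal $e,e'$,
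\begin{equation}\label{par}
\la\nabla_eY,e'\ra=0,\qquad\Rm(e,Y^h)Y^h=0.
\end{equation}
At $o$, the operator $\ad Y|_{\ngo_\infty}$ is block triangular with scalar diagonal blocks. Its symmetric part $L_Y$ is block diagonal, since the second sum in (\ref{theta}) vanishes. So it equals $L_Y$, and at $o$ we have $\nabla_UY=\nabla_YU-[Y,U]=0$ for $U\in\ngo_\infty$. By (\ref{par}) and skew-symmetry, $\nabla Y|_o=0$.

The orbit of $Y$ through $o$ is therefore a geodesic along which $\nabla Y=0$. For $V\in\ggo_\infty$, the Jacobi equation gives $[Y,[Y,V]]_o=-\Rm(V,Y)Y$, and this vector is vertical by (\ref{par}). Put
$$
\kg_0=\{V\in\ggo_\infty:V_o=0\},\qquad\pg_0=\{V\in\ggo_\infty:\nabla V|_o=0\}.
$$
We have shown that $(\ad Y)^2\ggo_\infty\subset\ngo_\infty+\kg_0$. Since $\ad Y$ is invertible modulo $\qg_\infty$,
\begin{equation}\label{span}
\ggo_\infty=\qg_\infty+(\ad Y)^{2m}\kg_0\qquad\forall m\geq0.
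\end{equation}

\smallskip\noindent{\it Step 4: a semisimple subalgebra.}
The space $\tg=\kg_0\oplus\pg_0$ is a Lie algebra, and the map $\theta$ equal to $I$ on $\kg_0$ and $-I$ on $\pg_0$ is an automorphism. The subspace $\jg=[Y,\rad\tg]$ is $\theta$-invariant. It lies in $[\tg,\rad\tg]$, so its elements act nilpotently on $\ggo_\infty$. By Lemma \ref{zeros}, $\jg\cap\kg_0=0$. Hence $\jg\subset\pg_0$ and $[Y,\jg]\subset\jg\cap\kg_0=0$. Thus $\ad Y$ is nilpotent on $\rad\tg$.

For large $m$, the Fitting component $\tg_*=(\ad Y)^{2m}\tg$ therefore satisfies $[\tg_*,\rad\tg]\subset\tg_*\cap\rad\tg=0$. The centralizer of $\rad\tg$ in $\tg$ is the direct sum of the center of $\rad\tg$ and a $\theta$-invariant semisimple ideal $\fg$, and so $\tg_*\subset\fg$. By (\ref{span}), the subalgebra $\kg=\fg\cap\kg_0$ satisfies
$$
\kg+\qg_\infty=\ggo_\infty.
$$
Consider the connected group of $\fg$ inside the simply connected group of $\fg\otimes\mathbb C$. It has finite center, and all representations of $\fg$ integrate to it. Its connected subgroup $K$ corresponding to $\kg$ is closed, being the identity component of the fixed group of $\theta$. As $\Ad(K)$ preserves the jet norm at $o$, the group $K$ is compact.

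\smallskip\noindent{\it Step 5: conclusion.}
A semisimple subalgebra persists when the ambient bracket is perturbed \cite[Theorem 2.5]{R}, and semisimple Lie algebras are rigid. So there are homomorphisms $\iota_j:\fg\to\ggo_j$ converging to the inclusion $\fg\subset\ggo_\infty$. Let $K_j\subset G_j$ be the connected subgroup corresponding to $\iota_j(\kg)$. Then $\Ad(K_j)$ is a homomorphic image of $K$. If $B\subset\kg$ is a ball with $\exp B=K$, it follows that $K_j\subset\exp(\iota_jB)\,Z(G_j)$.

The fields in $\iota_jB$ converge to fields vanishing at $o$. Hence the $K_j$-orbit of the image of $o_j$ in $M_j/Z(G_j)$ has diameter tending to zero. By Proposition \ref{bdd}, this orbit has a unique circumcenter for large $j$, which is fixed by $K_j$. In other words, $K_jx_j\subset Z(G_j)x_j$ for some $x_j\in M_j$.

Also, $\iota_j(\kg)+\qg_j=\ggo_j$ for large $j$. So the compact group $\Ad(K_j)$ has an open orbit in the connected manifold $G_j/N_{G_j}(\qg_j)$, and $G_j=N_{G_j}(\qg_j)K_j$. Therefore $M_j=N_{G_j}(\qg_j)x_j$. The identity component $Q^0_j$ of this normalizer is then transitive, a contradiction.
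\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{trans}, $Q^0$ is transitive. Thus $Q$-invariant functions are constant, and $w=-\log v_\ngo$ up to a constant, independently of $X$. Letting $\delta'\to\delta$ in Lemma \ref{aver} and Proposition \ref{pyth}, we get
$$
|P|\leq\delta,\qquad\Theta(\beta^+)\leq\delta^2/2.
$$

Fix $o\in M$, with isotropy algebra $\hg\subset\qg$, and identify $\ngo$ with the vertical space at $o$. Let $\ag\subset\qg$ be a subspace which evaluates isomorphically onto the horizontal space. Assume either that $\ag$ is invariant under the isotropy group (such an $\ag$ always exists), or that $\ag+\ngo$ is a transitive subalgebra. For an orthonormal basis $\{Y_a\}$ of $\ag$, put $A_a=\ad Y_a|_\ngo$ and $v=(\mu,A_1,\dots,A_k)$, where $\mu$ is the bracket of $\ngo$. In the formula \cite[7.38]{Bss} for the Ricci curvature, the mean curvature term on $\ngo$ equals $\Hess w$. So for $U\in\ngo$,
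$$
\Ric_w(U,U)=\la R(v)U,U\ra+\unc\sum\la[Y_a,Y_b],U\ra^2.
$$
By Koszul's formula, $\la[Y_a,Y_b],U\ra=2\la\nabla_{Y_a}U,Y_b\ra$, and therefore
\begin{equation}\label{std}
|[Y_a,Y_b]^v|\leq C\delta,\qquad|R(v)+I-\beta^+|\leq C\delta.
\end{equation}

Write $v=v_0+v_+$, where $v_0$ is the component in the kernel of $\pi(\beta^+)$. This is the structure induced on the graded algebra $\bigoplus F_\lambda/F_{>\lambda}$, on which $\qg$ acts through the algebra $\qg/\ngo$ of compact type. By (\ref{theta}), $|v_+|\leq C\delta$. For $E$ commuting with $\beta^+$ we have $\tr R(v)E=\tr R(v_0)E+\tr R(v_+)E$. Thus $|R(v_0)+I-\beta^+|\leq C\delta$, and Proposition \ref{flow} gives $v'=(\mu',A_a')$ with $|v-v'|\leq C\sqrt\delta$. Note that $\sum c_aA'_a$ and $\sum c_aA_a$ always have the same eigenvalues.

We claim that every $y$ in a Levi factor $\cg$ of $\qg$ is vertical everywhere. Otherwise $|y^h|$ attains a positive maximum, since $Q$ is transitive and acts on $\qg/\ngo$ through a compact group. Choose $o$ to be a maximum point. Lemma \ref{boch} gives $|L_e|^2\geq1-C\delta$ for $e=y^h_o/|y^h_o|$. Take $\ag$ invariant under the isotropy group, and $Y_1$ with value $e$, so that $Y_1\in\RR y+\ngo+\hg$. On each composition factor of $\ngo$, the algebra $\qg$ acts by real scalars plus skew-symmetric operators, and the scalar vanishes on $\cg+\ngo+\hg$. So the normal operator $A_1'$ has imaginary eigenvalues, and is skew-symmetric. Then $|L_e|=|S(A_1)|\leq C\sqrt\delta$, a contradiction.

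We can therefore choose $\ag\subset\rad\qg$. Since $[\qg,\rad\qg]\subset\ngo$, the space $\sg=\ag\oplus\ngo$ is a solvable ideal of $\qg$. It evaluates isomorphically onto $T_oM$, and hence onto every tangent space. Thus $M=S/\Gamma$, where $S$ is the corresponding solvmanifold and $\Gamma\subset S$ is discrete. For a unit vector $A\in\ag$ we have $\Hess w(A,A)=0$, since $[\ag,\ag]\subset\ngo$, and \cite[7.38]{Bss} gives
$$
-1+P(A,A)=\Ric(A,A)=-\tr S(\ad A|_\ngo)^2-\unm\sum|[A,Y_a]|^2.
$$
Together with (\ref{std}), this proves the estimates in (b).

The $A'_a$ commute, because $\ngo$ acts trivially on the graded algebra. As they are normal, their symmetric and skew-symmetric parts are mutually commuting derivations of $\mu'$. By (b), the Gram matrix $\mathcal G$ of the $S(A'_a)$ is $I+O(\sqrt\delta)$. Define $\lb'$ by $\lb'|_{\ngo\times\ngo}=\mu'$, $[\ag,\ag]'=0$ and
$$
\ad'Y_a|_\ngo=A'_a-S(A'_a)+\sum_b(\mathcal G^{-1/2})_{ab}\,S(A'_b).
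$$
This is a Lie bracket satisfying (i)--(iv), and $|\lb-\lb'|\leq C\sqrt\delta$. For both brackets, every nonzero element of $\ag$ has an eigenvalue with nonzero real part, so $\ngo$ is the nilradical. This proves (c).

We next show that $\Gamma$ is trivial. If $\exp U\exp A\in\Gamma$, with $U\in\ngo$ and $A\in\ag$, then its adjoint action on $\sg$ is orthogonal. By looking at eigenvalues we get $A=0$, and then $\ad U|_\sg=0$. So $U$ has constant length, and $\Ric(U,U)=|\nabla U|^2\geq0$. If $U\neq0$, its orbit through $o$ is a closed geodesic, which contradicts (\ref{loop}).

Finally, for each $\delta'>\delta$, the field $X$ in Lemma \ref{aver} normalizes $\sg$. After subtracting an element of $\sg$, we may assume that $X_o=0$. Then $D=\ad X|_\sg$ is a derivation which equals $-\nabla X|_o$, so $|\Ric+I-S(D)|\leq\delta'$. Since $S(\Der(\sg))$ is a finite-dimensional subspace, (a) follows.
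\end{proof}

Although $\lb$ itself need not be bounded, closeness of the brackets implies closeness of the metrics.

\begin{corollary}\label{metric}
Let $(M,g)$ be as in Theorem \ref{main}. There are a solsoliton $(S',g')$ with $c=-1$ and a diffeomorphism $\Phi:S'\to M$ such that $|\Phi^*g-g'|\leq C_{n,r}\sqrt\delta$ on the ball of radius $r$ about the identity, for every $r>0$.
\end{corollary}

\begin{proof}
Parametrize both groups by $(U,A)\mapsto\exp U\exp A$, for $U\in\ngo$ and $A\in\ag$. The Maurer--Cartan form is
$$
e^{-\ad A}\int_0^1e^{-t\ad U}dU\,dt+\int_0^1e^{-t\ad A}dA\,dt.
$$
The bracket $\mu'$ is bounded, and $e^{t\ad'A}$ has operator norm at most $e^{|tA|}$ by (iv). So on the $r$-ball of $S'$, the coordinates, the form of $S'$ and its inverse are bounded in terms of $n$ and $r$. By Duhamel's formula, the two forms differ there by at most $C_{n,r}\sqrt\delta$.
\end{proof}

\section{Examples of approximate solitons}\label{exa}

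Both examples below are groups $\RR Y\ltimes\RR^{n-1}$ with $\ad Y|_{\RR^{n-1}}=A$, where $n\geq3$ and $Y$ is a unit vector orthogonal to $\RR^{n-1}$. Their Ricci operator is given by
$$
\Ric Y=-|S(A)|^2Y,\qquad\Ric|_{\RR^{n-1}}=\unm[A,A^t]-(\tr A)S(A).
$$
For the derivation $D$ with $DY=0$ and $D|_{\RR^{n-1}}=I-(\tr A)A$, we get
\begin{equation}\label{err}
|\Ric+I-S(D)|^2=(1-|S(A)|^2)^2+\unc|[A,A^t]|^2.
\end{equation}

\begin{example}[The exponent is optimal]\label{ex1}
Let $A_0=a\operatorname{diag}(1,1,2,\dots,n-2)$, with $a>0$ chosen so that $|A_0|=1$, and let $A_\tau=A_0+a\tau E_{12}$. By (\ref{err}), the solvmanifold $S_\tau$ is a $\tau^2$-soliton. For small $\tau>0$ its Ricci eigenvalues are distinct, so the identity component of its isometry group is $S_\tau$. Thus the metric Lie algebra in Theorem \ref{main} can only be that of $S_\tau$.

Suppose that, along a sequence $\tau\to0$, some solsoliton bracket is at distance $o(\tau)$ from that of $S_\tau$. Its nilradical is then a hyperplane within $o(\tau)$ of $\RR^{n-1}$. By (iii), there is a normal matrix $A_0+E$ with $E=a\tau E_{12}+o(\tau)$. Compress the equation $[A_0+E,A_0+E^t]=0$ to the two-dimensional eigenspace of $A_0$. The terms linear in $E$ drop out, leaving $a^2\tau^2[E_{12},E_{21}]+o(\tau^2)=0$, which is impossible.

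Hence $\sqrt\delta$ cannot be replaced by $o(\sqrt\delta)$ in Theorem \ref{main} (c). Since $A_\tau$ is not diagonalizable over $\mathbb C$, the example also shows that the group $S$ itself need not admit a solsoliton.
\end{example}

\begin{remark}
Example \ref{ex1} concerns the distance between brackets. We do not know whether the exponent in Corollary \ref{metric} is also optimal.
\end{remark}

\begin{example}[The threshold depends on the dimension]
Let $E$, $F=E^t$ and $H=[E,F]$ be the standard generators of the irreducible representation of $\mathfrak{sl}_2(\RR)$ on $\RR^{n-1}$. Then $|H|^2=2|E|^2=n(n-1)(n-2)/3$. For $\tau>0$, the matrix
$$
A=\tfrac{2}{|H|}(E-\tau^2F)
$$
is conjugate to a multiple of $E-F$, so $e^{tA}$ is periodic. The metric therefore descends to a group $S^1\ltimes\RR^{n-1}$. So does the vector field defined by $D$, which only dilates $\RR^{n-1}$. As $\tau\to0$, the right side of (\ref{err}) tends to $4/|H|^2$. These homogeneous manifolds are not simply connected, and so any admissible constant in Theorem \ref{main} satisfies
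$$
\varepsilon_n\leq\sqrt{\frac{12}{n(n-1)(n-2)}}.
$$
\end{example}

\end{document}
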